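\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\LL}{{\mathfrak L}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Alb}{Alb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Abstract homomorphisms into birational groups]{On abstract homomorphisms of isotropic algebraic groups into groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

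\begin{abstract}
We prove a nonlinear version of Borel--Tits rigidity. Let $\Gamma$ be the group $G(k)^+$ for an isotropic semisimple group $G$ over any field $k$ of characteristic zero, or an elementary Chevalley group of rank $\geq 2$ over any commutative $\Q$-algebra. We show that every abstract action of $\Gamma$ by birational transformations on a variety of characteristic zero is algebraic: on the geometric generic fiber over the field of invariants, it comes from a homomorphism into a linear algebraic group. No restriction is placed on the dimension. In particular, every action of $SL_n(\Q)$, $n\geq 2$, by automorphisms of an affine variety extends to a regular action of $SL_n$. We also treat finitely generated groups such as $SL_n(\Z[1/N][t])$, $n \geq 3$, when the dimension is at most the number of primes dividing $N$.
\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

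Our aim is to describe all abstract actions of isotropic semisimple groups, and of Chevalley groups over $\Q$-algebras, by birational transformations of algebraic varieties. As a special case, we show that if $X$ is a variety of any dimension over an algebraically closed field of characteristic 0, then every homomorphism $SL_n(\Q)\to\Bir(X)$ comes from a regular action of $SL_n$ on a birational model of $X$ (see Corollary \ref{C-number}).

For linear representations, rigidity statements of this kind go back to Bass, Milnor, and Serre \cite{BMS}, Borel and Tits \cite{BT}, and Margulis \cite{Mar}. I.~Rapinchuk obtained standard descriptions for the representations of Chevalley groups of rank $\geq2$ over various commutative rings, including fields of characteristic 0 \cite{IR} and the coordinate rings of smooth affine curves over number fields \cite{IR2}.

Much less is known when the target $GL_m$ is replaced by $\Bir(X)$, or even by the group of polynomial automorphisms of affine space. For surfaces there are rigidity theorems of D\'eserti \cite{De} for $SL_3(\Z)$, of Cantat \cite{Ca1} for Kazhdan groups, and of Blanc and D\'eserti \cite{BD} for $GL_2(\Q)$. In higher dimension, Cantat \cite{Ca2} treated the actions of $PGL_{n+1}(\mathbb C)$ in dimension $\leq n$, and Cantat and Xie \cite{CX} those of $SL_{n+1}(\Z)$ in the same range. Cantat and Zeghib \cite{CZ} classified holomorphic actions of higher rank lattices on compact K\"ahler manifolds whose dimension exceeds the rank by one. In all of these results, the dimension is small relative to the group. The parallel problem for actions of groups of rational points on manifolds is discussed in \cite{GC}. We believe that the question of algebraicity of actions on affine varieties has also been raised in lectures of Rapinchuk, although we know of no written source.

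We now fix the setting. Let $K$ be an algebraically closed field of characteristic 0, and let $X$ be an irreducible $K$-variety with function field $L$. Suppose that a group $\Gamma$ acts on $X$ birationally, and that the field of invariants $F=L^\Gamma$ is algebraically closed in $L$. Then $\Gamma$ acts on the field $\bar L=L\otimes_F\bar F$, the function field of the geometric generic fiber of $X$ over $F$. We call the action {\it algebraic} if there exist a connected linear algebraic group $H$ over $\bar F$, a homogeneous space $Y$ of $H$ with $\bar F(Y)=\bar L$, and a homomorphism
$$
\sigma\colon\Gamma\to H(\bar F)
$$
with Zariski-dense image, such that $\Gamma$ acts on $\bar L$ through $\sigma$.

For a semisimple group $G$ over a field $k$ of characteristic 0, we write $G(k)^+$ for the subgroup of $G(k)$ generated by the unipotent elements. For a reduced irreducible root system $\Phi$ and a commutative ring $R$, we write $E(\Phi,R)$ for the elementary subgroup of the simply connected Chevalley group $G_\Phi(R)$.

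\begin{thm}\label{T-main}
Let $\Gamma$ be one of the following groups:

\noindent {\rm (i)} $G(k)^+$, where $G$ is an isotropic semisimple group over a field $k$ of characteristic 0;

\noindent {\rm (ii)} $E(\Phi,R)$, where $\Phi$ has rank $\geq2$ and $R$ is a commutative $\Q$-algebra.

\noindent Then for every irreducible $K$-variety $X$, every homomorphism $\rho\colon\Gamma\to\Bir(X)$ defines an algebraic action.
\end{thm}

\begin{rem}\label{R-1}
(a) Groups of $k$-rank one are allowed in (i), and no relation between $k$ and $K$ is assumed. The theorem reduces the study of birational actions of $\Gamma$ to that of its linear representations. Combined with \cite{IR} and \cite{IR2}, it gives standard descriptions in terms of ring homomorphisms (see Theorem \ref{T-standard}).

\noindent (b) In general one has to pass to the generic fiber, as the action of $SL_2(K(t))$ on $\mathbb P^1\times\mathbb A^1$ shows.

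\noindent (c) The statement fails for $R=\Z$. Every finite-index subgroup of $SL_n(\Z)$ acts on $\G_m^n$ by monomial maps of unbounded degree and has no nonconstant invariants.
\end{rem}

Over number fields the generic fiber is not needed.

\begin{cor}\label{C-number}
Let $G$ be a simply connected, absolutely almost simple, isotropic group over a number field $k$, and set $\mathcal G=R_{k/\Q}G$. Then every homomorphism $G(k)\to\Bir(X)$ is the restriction of a regular action of $\mathcal G_K$ on a birational model of $X$. If $X$ is affine and $G(k)$ acts by automorphisms, then this model can be taken to be $X$.
\end{cor}

The method also applies to finitely generated groups, provided that enough primes are inverted. Following \cite{IR}, we call $(\Phi,R)$ a {\it nice pair} if $2\in R^\times$ when $\Phi$ contains $\mathsf B_2$, and $6\in R^\times$ when $\Phi=\mathsf G_2$.

\begin{thm}\label{T-fg}
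Let $(\Phi,R)$ be a nice pair, where $\Phi$ has rank $\geq2$ and $R$ is a finitely generated commutative ring in which at least $\dim X$ prime numbers are invertible. Then every homomorphism $E(\Phi,R)\to\Bir(X)$ defines an algebraic action of a subgroup of finite index.
\end{thm}

Both theorems rest on the following result about a single transformation. We call $g\in\Bir(X)$ {\it unipotent} if it is the time-one map of a regular action of $\G_a$ on a birational model of $X$.

\begin{thm}\label{T-key}
Let $u,a_1,\dots,a_m\in\Bir(X)$. Suppose that the $a_i$ commute and that
$$
a_iua_i^{-1}=u^{q_i}\qquad(1\leq i\leq m)
$$
for multiplicatively independent integers $q_1,\dots,q_m\geq2$. If $m\geq\dim X$, then some positive power of $u$ is unipotent.
\end{thm}

We do not know whether $m=1$ suffices in Theorem \ref{T-key}, or whether one prime suffices in Theorem \ref{T-fg}.

The paper is arranged as follows. After reviewing degrees of birational maps in \S\ref{S-2}, we prove two upper bounds for degrees in \S\ref{S-3}. In the situation of Theorem \ref{T-key}, they produce a large number of fractional powers of $u$ of small degree. In \S\ref{S-4} we show that there cannot be so many unless a power of $u$ is unipotent. Consequently, the unipotent elements of $\Gamma$ give rise to rational vector fields on $X$. In \S\ref{S-5} we give a criterion for such vector fields to generate an algebraic group, and in \S\ref{S-6} we verify it and prove Theorems \ref{T-main} and \ref{T-fg}. Applications, including Corollary \ref{C-number}, are given in \S\ref{S-7}.

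\vskip2mm

\noindent {\bf Notations and conventions.} We set $d=\dim X$ and assume $d\geq1$. A {\it model} is a variety with function field $L$. We identify $\Bir(X)$ with $\mathrm{Aut}_K(L)$ by $gf=f\circ g^{-1}$, and rational vector fields with elements of $\Der_K(L)$. We write $\Ad(g)\delta=g\delta g^{-1}$.

\section{A brief review of degrees and bounded groups}\label{S-2}

We may assume that $X$ is smooth and projective, and we fix a very ample divisor $D$ on it. We consider numerical classes of $\R$-divisors on smooth projective models, identifying each class with its pullbacks to higher models. We write $A\leq B$ if $B-A$ is pseudo-effective on a common model. The group $\Bir(X)$ acts on these classes, preserving sums, the order, and intersection numbers.

Intersection numbers of nef classes are nonnegative and monotone in each argument, and they are positive if the classes are also big. We will use two further standard facts (see \cite[\S1.6 and Theorem 2.2.15]{La}). The first is the Khovanskii--Teissier inequality: for nef classes $B,C,M$, the sequence $i\mapsto(C\cdot B^i\cdot M^{d-1-i})$ is log-concave. The second is Siu's inequality: if $C$ is nef and $N$ is big and nef, then
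\begin{equation}\label{E-Siu}
C\leq d\,\frac{(C\cdot N^{d-1})}{(N^d)}\,N.
\end{equation}
Its use in the study of degrees is due to Dang \cite{Da}.

For $g\in\Bir(X)$, put
$$
\deg g=(gD\cdot D^{d-1}),\qquad \ell(g)=\min\{s\geq0 \mid gD\leq e^sD,\ g^{-1}D\leq e^sD\}.
$$
Then $\ell$ is symmetric and subadditive, and $\deg(gh)\leq e^{\ell(h)}\deg g$. By \eqref{E-Siu}, a change of the pair $(X,D)$ changes $\deg$ by a bounded factor. Also by \eqref{E-Siu}, it is equivalent to require that $\deg g$, or $\ell(g)$, or the degree $((D+gD)^d)$ of the graph of $g$, be bounded on a given subset of $\Bir(X)$. Such subsets are called {\it bounded}. A finite product of bounded sets is bounded, and so is an algebraic group acting on a model. The converse is Weil's regularization theorem.

\begin{thm}[\cite{We}; see also {\cite[\S2]{Ca2}}]\label{T-Weil}
A bounded subgroup of $\Bir(X)$ is a Zariski-dense subgroup of an algebraic group that acts regularly and faithfully on a model of $X$.
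\end{thm}

This algebraic subgroup of $\Bir(X)$ does not depend on the model, and we call it the {\it closure} of the bounded group. Its Lie algebra is a subalgebra of $\Der_K(L)$. Recall that an algebraic group generated by copies of $\G_a$ is connected and linear, and that it is unipotent if it is also nilpotent.

\begin{lemma}\label{L-ring}
Let $H\subset\Bir(X)$ be a unipotent algebraic group with Lie algebra $\h$, and let $F=L^H$. Let $\h_0\subset\h$ be a subalgebra whose common kernel in $L$ is $F$. Let $A$ be the ring of all $f\in L$ killed by all sufficiently long products of elements of $\h_0$. Then $A$ is independent of $\h_0$. It is a localization of a smooth finitely generated $K$-algebra, its fraction field is $L$, and its only $\h$-stable ideals are $0$ and $A$. The group $H$ acts on $A$ by the exponentials of the elements of $\h$.
\end{lemma}

\begin{proof}
The group $H$ acts on a smooth affine model $\mathrm{Spec}\,B$. Indeed, by Sumihiro's theorem, a smooth stable open set embeds equivariantly in a projective space, and we can remove the zero set of an invariant form vanishing on its boundary.

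A nonzero $\h_0$-stable ideal of $B$ contains a nonzero element killed by $\h_0$, that is, a nonzero element of $B\cap F$. Every $f\in A$ lies in a finite-dimensional $\h_0$-stable subspace $W\subset L$, and $\{b\in B\mid bW\subset B\}$ is such an ideal. Hence $A$ is the localization of $B$ at the nonzero elements of $B\cap F$. All the assertions follow.
\end{proof}

It follows that $g\in\Bir(X)$ is unipotent if and only if $L$ is generated as a field by elements killed by powers of $g-1$. In this case $\delta=\log g$ is a derivation of $L$, its kernel is $L^g$, and it determines the group $\{\exp(t\delta)\mid t\in K\}$. If $\eta\in\Der_K(L)$ is killed by a power of $\ad\delta$, then $\eta$ preserves the ring $A$ attached to $\h=K\delta$. Computing on $A$, we get
\begin{equation}\label{E-Ad}
\Ad(\exp t\delta)\,\eta=\exp(t\ad\delta)\,\eta .
\end{equation}

\section{On the degrees of some products}\label{S-3}

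This section contains two estimates. The first is a birational counterpart of the theorem of Dinh and Sibony \cite{DS} on commuting automorphisms of compact K\"ahler manifolds.

Let $a\colon\Z^m\to\Bir(X)$ be a homomorphism. The function $\|x\|=\lim_{j\to\infty}\ell(a(jx))/j$ on $\Z^m$ is symmetric, homogeneous and subadditive. It therefore extends to a seminorm on $\R^m$.

\begin{prop}\label{P-rank}
The seminorm $\|\cdot\|$ vanishes on a subspace of codimension at most $d-1$.
\end{prop}

\begin{proof}
For $x\in\R^m$, define $a(x)$ by taking integer parts of the coordinates. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. For a nonempty finite set $S\subset\R^m$, put
$$
D_n(S)=\sum_{x\in S}a(nx)D,\qquad \varphi(S)=\lim_{n\to\omega}\frac1n\log\,(D_n(S)^d).
$$
There is a constant $c$ such that $a(nx)D\leq e^{c(n|x-y|+1)}a(ny)D$ for all $x,y,n$. Hence $\varphi$ is finite, and Lipschitz for the Hausdorff distance. It is also monotone and invariant under translations. We need two more properties.

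First, $(D_n(S)^d)$ is a sum of $|S|^d$ intersection numbers, each of which is at most $(D_n(S')^d)$ for some $S'\subset S$ with $|S'|\leq d$. Therefore
\begin{equation}\label{E-breadth}
\varphi(S)=\max\{\varphi(S')\mid S'\subset S,\ 1\leq|S'|\leq d\}.
\end{equation}
Second, let $M=D_n(S)$, $g=a(ny)$ and $\theta=((M+gM)^d)/(M^d)$. The number $((M+gM)^d)$ is at least $d\,(g^{\pm1}M\cdot M^{d-1})$, so \eqref{E-Siu} gives $g^{\pm1}M\leq\theta M$. Thus $\ell(g^j)\leq j\log\theta+O(1)$ as $j\to\infty$. Dividing by $j$ and then by $n$, and passing to the limits, we obtain
\begin{equation}\label{E-move}
\|y\|\leq\varphi(S\cup(S+y))-\varphi(S).
\end{equation}

Call $S$ {\it irredundant} if $\varphi(S')<\varphi(S)$ for every nonempty proper subset $S'$. Singletons are irredundant. Let $r$ be the largest size of an irredundant set, so that $r\leq d$ by \eqref{E-breadth}. The $r$-tuples of distinct points that form an irredundant set make up a nonempty open subset of $(\R^m)^r$. By Rademacher's theorem, this subset contains a point $(x_1,\dots,x_r)$ at which the function $\varphi(\{x_1,\dots,x_r\})$ is differentiable. Let $S=\{x_1,\dots,x_r\}$, and let $\chi_1,\dots,\chi_r\in(\R^m)^*$ be the partial differentials. Their sum is zero by translation invariance, so their common kernel has codimension at most $d-1$.

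Let $y$ lie in this kernel, and put $S_\varepsilon=S\cup(S+\varepsilon y)$ for small $\varepsilon>0$. Choose a minimal nonempty subset $S'\subset S_\varepsilon$ with $\varphi(S')=\varphi(S_\varepsilon)$. It is irredundant, so $|S'|\leq r$. It meets each pair $\{x_i,x_i+\varepsilon y\}$. Indeed, otherwise it would lie within $O(\varepsilon)$ of a proper subset of $S$, which would give $\varphi(S')<\varphi(S)\leq\varphi(S_\varepsilon)$. Hence $S'$ contains exactly one point of each pair, and so $\varphi(S_\varepsilon)=\varphi(S)+o(\varepsilon)$. Now \eqref{E-move} gives $\varepsilon\|y\|=o(\varepsilon)$, that is, $\|y\|=0$.
\end{proof}

The obvious bound for the degree of a product of $n$ maps of degree at most $\theta$ involves $\theta^n$. Our second estimate replaces this by $\theta^{d-1}$ when the maps almost preserve some big and nef class, however far that class is from $D$. It is modeled on an inequality of Bochi \cite{Bo} for products of matrices, and its proof is close in spirit to the recursive inequalities of Xie \cite{Xi}.

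\begin{prop}\label{P-product}
Let $M$ be a big and nef class and let $\theta,\mu\geq1$. Suppose that $g_1,\dots,g_n\in\Bir(X)$ satisfy $g_iD\leq\theta D$ and $g_iM\leq\mu M$. Then
$$
\deg(g_n\cdots g_1)\leq(2^d\mu)^n\,\theta^{d-1}\,(D^d).
$$
\end{prop}

\begin{proof}
For a big and nef class $C$, put $c_j=(C\cdot D^j\cdot M^{d-1-j})$ and $c_{-1}=0$. Put also $b_j=(D^j\cdot M^{d-j})$. We claim that
\begin{equation}\label{E-two}
C\leq\frac{2^{d-1}}{b_j}\,(c_{j-1}D+c_jM)\qquad(0\leq j\leq d-1).
\end{equation}
For $j=0$ this follows from \eqref{E-Siu}. For $j\geq1$, let $t=c_j/c_{j-1}$ and $N=D+tM$. The sequence $c_it^{-i}$ is log-concave and takes equal values at $j-1$ and $j$, so it is maximal there. Hence $(C\cdot N^{d-1})\leq2^{d-1}c_jt^{d-1-j}$. Since $(N^d)\geq d\,b_jt^{d-j}$, inequality \eqref{E-Siu} gives \eqref{E-two}.

Set $y_j(C)=c_j/b_{j+1}$. Apply $g=g_i$ to \eqref{E-two}, intersect with $D^j\cdot M^{d-1-j}$, and divide by $b_{j+1}$. The result is
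$$
y_j(gC)\leq2^{d-1}\bigl(\theta\,y_{j-1}(C)+\mu\,y_j(C)\bigr).
$$
As $y_j(D)=1$ for $0\leq j\leq d-1$, induction on $n$ gives $y_j(g_n\cdots g_1D)\leq(2^d\mu)^n\theta^j$. The case $j=d-1$ is the proposition.
\end{proof}

\section{Transformations conjugate to their powers}\label{S-4}

Suppose that $u,a\in\Bir(X)$ satisfy $aua^{-1}=u^q$ with $q\geq2$, and let $\Lambda=\Z[1/q]$. The formula $u^{j/q^n}=a^{-n}u^ja^n$ defines a homomorphism $\Lambda\to\Bir(X)$, $t\mapsto u^t$.

\begin{prop}\label{P-count}
If no positive power of $u$ is unipotent, then there are constants $C,\kappa>0$ such that for all $T\geq1$,
$$
\#\{t\in\Lambda\mid\deg u^t\leq T\}\leq C\,T^\kappa.
$$
\end{prop}

For automorphisms of affine varieties, this follows from a dimension count of the kind used by Urech \cite{Ur}. To carry out such a count in general, we use the action of $\Bir(X)$ on hypersurfaces, as in the work of Cantat and Cornulier \cite{CC} and of Lonjou and Urech \cite{LU}.

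\begin{proof}
We are free to change the model $X$. We may also replace $u$ by a positive power, which replaces $\Lambda$ by a subgroup of finite index. Choose a finitely generated field $k_0\subset K$ over which $X,D,u,a$ are defined and for which $X(k_0)\neq\emptyset$. In this proof we regard $X$ as a $k_0$-variety, with function field $L_0$. An object is called {\it periodic} if its $u$-orbit is finite. We will repeatedly use the following fact.

\vskip1mm
\noindent $(*)$ {\it A homomorphism from $\Lambda$ to a finitely generated abelian group, to the automorphism group of such a group, or to the multiplicative group of a finitely generated field has finite image.}
\vskip1mm

\noindent Indeed, the image is $q$-divisible. Abelian subgroups of $GL_n(\Z)$ are finitely generated, and the multiplicative group of a finitely generated field is the product of a finite group and a free abelian group.

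\vskip2mm
\noindent {\it Step 1: periodic functions.} Let $P\subset L_0$ be the subfield of periodic elements. It is algebraically closed in $L_0$ and stable under $a^{\pm1}$. As it is finitely generated, some $u^n$ acts trivially on it. Conjugating by $a$, we see that $n\Lambda$ acts trivially. So we may assume that $\Lambda$ fixes $P$ pointwise.

For a finite extension $P'/P$, the group $\Lambda$ acts on the field $L_0\otimes_PP'$, whose periodic elements are those of $P'$. For nonzero $w$ in this field and $n\geq1$, we claim that
\begin{equation}\label{E-eigen}
u^nw/w\in P'\quad\Longrightarrow\quad w\in P'.
\end{equation}
Indeed, $u^tw/w$ is then fixed by $u^n$ for each $t\in\Lambda$, so it lies in $P'$. Thus $t\mapsto u^tw/w$ is a homomorphism $\Lambda\to P'^\times$, and $w$ is periodic by $(*)$.

Let $\pi\colon X\to\Alb(X)$ be the Albanese map, and let $P_0\subset L_0$ be the function field of its image. The group $\Lambda$ acts on $\Alb(X)$ by affine maps defined over $k_0$. Apply $(*)$ first to the linear parts, which act faithfully on the first homology. Then apply it to the translations, using that $\Alb(X)(k_0)$ is finitely generated by the Mordell--Weil--N\'eron theorem. The action thus has finite image, and so $P_0\subset P$.

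\vskip2mm
\noindent {\it Step 2: an invariant set of divisors.} Let $\Sigma$ be the set of prime divisors of $X$, viewed as a subset of the set of normalized discrete valuations of $L_0/k_0$. For a birational map $g$, the symmetric difference $\Sigma\triangle g\Sigma$ is finite, and its size is subadditive in $g$. Hence only finitely many $u$-orbits of valuations meet both $\Sigma$ and its complement. Call these orbits {\it mixed}.

Along an infinite mixed orbit, the indicator function of $\Sigma$ is eventually constant in both directions. The two limiting values agree. Otherwise we would have $|\Sigma\triangle u^n\Sigma|\geq n$ for all $n$, whereas $u^{q^j}=a^jua^{-j}$ gives $|\Sigma\triangle u^{q^j}\Sigma|=O(j)$.

Let $\Sigma'$ be the union of the infinite orbits that have all but finitely many of their members in $\Sigma$. This set is independent of the model and is stable under the centralizer of $u$, in particular under $\Lambda$. The set $\Sigma'\setminus\Sigma$ is finite and consists of divisorial valuations. After blowing up $X$, we may therefore assume that $\Sigma'\subset\Sigma$. (The new smooth model has a rational point by the Lang--Nishimura lemma.) By the previous paragraph, the set $\Sigma_0$ of nonperiodic elements of $\Sigma\setminus\Sigma'$ is finite.

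For $w\in L_0^\times$, let $\dv'w$ be the part of $\dv w$ supported on $\Sigma'$. The map $\dv'$ is $\Lambda$-equivariant.

\vskip2mm
\noindent {\it Step 3: $\dv'w=0$ if and only if $w\in P$.} If $w$ is periodic, then so is the divisor $\dv'w$, which must then be zero.

Conversely, suppose $\dv'w=0$. A prime divisor that occurs in some $\dv(u^jw)$, $j\in\Z$, either lies in $\Sigma_0$ or is periodic. In the second case, its orbit is mixed or meets the support of $\dv w$. So only finitely many prime divisors occur, and the $u^jw$ generate a free abelian group $W\subset L_0^\times/k_0^\times$ of finite rank. A single power $u^n$ fixes all periodic elements of $\mathrm{Hom}(W,\Z)$. Hence all periodic valuations vanish on $w'=u^nw/w$, as do those in $\Sigma'$.

The functions with these two properties form, modulo $k_0^\times$, a $\Lambda$-stable group that embeds in $\Z^{\Sigma_0}$. By $(*)$, some power of $u$ multiplies $w'$ by a constant. Applying \eqref{E-eigen} twice, we get $w'\in P$ and then $w\in P$.

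\vskip2mm
\noindent {\it Step 4: linearization.} The divisor class group of $X$ is finitely generated, since $k_0$ is. So is its quotient $\Z^{(\Sigma')}/\dv'(L_0^\times)$, and by $(*)$ we may assume that $\Lambda$ acts trivially on this quotient. Choose an effective divisor $\Delta$ supported on $\Sigma'$ such that the $P$-vector space
$$
V=\{f\in L_0^\times\mid\dv'f+\Delta\geq0\}\cup\{0\}
$$
contains generators $f_0=1,f_1,\dots,f_N$ of the field $L_0$. For $t\in\Lambda$, choose $w_t$ with $\dv'w_t=u^t\Delta-\Delta$, and put $\Theta_tf=w_t\cdot u^tf$. Then
$$
\dv'(\Theta_tf)+\Delta=u^t(\dv'f+\Delta),
$$
so $\Theta_t$ is a $P$-linear automorphism of $V$. By Step 3, $\Theta_s\Theta_t\in P^\times\Theta_{s+t}$.

Suppose that all the $f_i$ lie in a finite-dimensional $\Theta_1$-stable subspace $V_0$. By \eqref{E-eigen}, the ratio of two eigenvectors of $\Theta_1$ in $V_0\otimes_PP'$ lies in $P'$. So $\Theta_1|_{V_0}$ has a single eigenvalue, which must lie in $P$. If $v_0\in V_0$ is an eigenvector, then $u$ acts unipotently on $v_0^{-1}V_0$, and this space generates $L_0$. Thus $u$ is unipotent, contrary to our assumption.

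Hence some $f=f_i$ lies in no finite-dimensional $\Theta_1$-stable subspace. Then {\it the elements $\Theta_tf$, $t\in\Lambda$, are linearly independent over $P$.} Indeed, a linear relation would show that $f$ is killed by a nonzero polynomial in $\Theta_{1/q^n}$ for some $n$, and $\Theta_1$ is proportional to a power of this operator.

\vskip2mm
\noindent {\it Step 5: counting.} Consider the effective divisors $Z_t=u^t(\dv'f+\Delta)$ on $X$. Choose a nonconstant function $\psi$ whose divisor of zeros contains $Z_0$. Then $Z_t$ is contained in the divisor of zeros of $u^t\psi$. By \eqref{E-Siu}, the nef class $\psi^*\mathcal O_{\mathbb P^1}(1)$ is at most $cD$ for some $c$. Hence $(Z_t\cdot D^{d-1})\leq c\deg u^t$.

It follows that the $Z_t$ with $\deg u^t\leq T$ fall into $O(T^r)$ classes modulo algebraic equivalence over $K$, where $r$ is the Picard number. Fix one class and a member $Z_s$ of it. For any other member $Z_t$, the line bundle $\mathcal O(Z_t-Z_s)$ is a pullback from $\Alb(X)$. So there is $\psi_t\in L_0^\times$ whose divisor agrees with $Z_t-Z_s$ except along prime divisors that do not dominate $\pi(X)$. The valuations of these prime divisors are nontrivial on $P_0\subset P$, so they are not in $\Sigma'$. By Step 3, $\psi_t\in P^\times\cdot\Theta_tf/\Theta_sf$.

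The $\psi_t$ are therefore $P_0$-linearly independent sections of $\mathcal O(Z_s)$ on the generic fiber $X_\eta$ of $X\to\pi(X)$. A subvariety of degree $e$ in projective space is an intersection of hypersurfaces of degree $e$, so $Z_s$ is contained in a member of $|nD|$ with $n=O(T)$. Hence the number of indices $t$ in our class is at most $h^0(X_\eta,nD)=O(T^d)$. The proposition follows with $\kappa=r+d$.
\end{proof}

\noindent {\it Proof of Theorem \ref{T-key}.} Suppose that no positive power of $u$ is unipotent. We apply Proposition \ref{P-count} with $a=a_1\cdots a_m$ and $q=q_1\cdots q_m$. Note that $a_iu^ta_i^{-1}=u^{q_it}$ for all $t\in\Lambda$.

Fix a nonzero $x\in\Z^m$, and put $b=\prod a_i^{x_i}$ and $r=\prod q_i^{x_i}$. Let $h$ be the larger of the numerator and the denominator of $r$. By multiplicative independence, $\log h\geq c|x|$ for a constant $c>0$ independent of $x$. For $s\geq1$, consider the numbers
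$$
t=c_0+c_1r+\dots+c_{s-1}r^{s-1},\qquad c_i\in\{0,1,\dots,h-1\}.
$$
There are $h^s$ distinct such numbers, because $r$ is not a root of a nonzero integer polynomial whose coefficients are less than $h$ in absolute value. The map $u^t$ is the product of the $s$ maps $g_i=u^{c_ir^i}=b^iu^{c_i}b^{-i}$, and
$$
\ell(g_i)\leq2s\ell(b)+h\ell(u).
$$

For fixed $s$, all possible $g_i$ have the form $v^j$ with $0\leq j\leq J$, for some $J\geq1$ and some $v=u^{1/q^n}$. Let $\varepsilon=(\log2)/J$. Since $\ell(v^{q^j})=O(j)$, there is $p\geq1$ with $v^pD\leq e^{\varepsilon p}D$. The class $M=\sum_{j=0}^{p-1}e^{-\varepsilon j}v^jD$ then satisfies $vM\leq e^\varepsilon M$, and so $g_iM\leq2M$. Proposition \ref{P-product} gives
$$
\log\deg u^t\leq s(d+1)\log2+(d-1)\bigl(2s\ell(b)+h\ell(u)\bigr)+\log\,(D^d)
$$
for all $h^s$ values of $t$. Comparing with Proposition \ref{P-count} and letting $s\to\infty$, we find
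$$
c|x|\leq\log h\leq\kappa\bigl((d+1)\log2+2(d-1)\ell(b)\bigr).
$$
Replacing $x$ by its multiples yields $c|x|\leq2\kappa(d-1)\|x\|$, where $\|\cdot\|$ is the seminorm of \S\ref{S-3} for $a_1,\dots,a_m$. This inequality extends to all $x\in\R^m$, which contradicts Proposition \ref{P-rank} since $m\geq d$. \hfill$\Box$

\begin{cor}\label{C-unip}
Let $t\mapsto u^t$ be a homomorphism $\Q\to\Bir(X)$, and let $c\mapsto a_c$ be a homomorphism $\Q^\times\to\Bir(X)$ with $a_cu^ta_c^{-1}=u^{c^2t}$. Then every $u^t$ is unipotent.
\end{cor}

\begin{proof}
By Theorem \ref{T-key}, $u^n$ is unipotent for some integer $n\geq1$. So are its conjugates $u^{nc^2}$ and their integer powers, and these exhaust the $u^t$.
\end{proof}

\section{Rigidity and ad-nilpotent vector fields}\label{S-5}

We now give a criterion for unipotent transformations to generate an algebraic group. Its proof uses birational versions of arguments known for affine varieties; compare \cite{AFKKZ} for the transitivity step and \cite{KZ} for the passage from the Lie algebra to the group.

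\begin{prop}\label{P-criterion}
Let $\Gamma\subset\Bir(X)$ be generated by a set of unipotent elements, let $\mathcal D$ be the set of their logarithms, and let $\LL$ be the Lie algebra over $\Q$ generated by $\mathcal D$. Suppose that for each $\delta\in\mathcal D$, some power of $\ad\delta$ vanishes on $\LL$. Then the action of $\Gamma$ is algebraic, and so is the action of each subgroup of finite index.
\end{prop}

\begin{proof}
A subgroup of finite index contains a positive power of each generator. So for it, as for $\Gamma$, the field of invariants $F$ is the common kernel of $\mathcal D$. This field is algebraically closed in $L$. Replacing $K$ and $L$ by $\bar F$ and $L\otimes_F\bar F$, we may assume that $L^\Gamma=K$. The case $L=K$ is trivial. Let $\tilde\Gamma$ be the group generated by the $\exp(t\delta)$ with $t\in K$ and $\delta\in\mathcal D$. By \eqref{E-Ad}, it preserves the $K$-span $K\LL$.

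\vskip1mm
\noindent {\it Transitivity.} For $\delta_1,\dots,\delta_n\in\mathcal D$ and $t\in K^n$, put $\phi(t)=\exp(t_1\delta_1)\cdots\exp(t_n\delta_n)$. The closure $Z\subset X\times X$ of the union of the graphs of the $\phi(t)$ is irreducible and contains the diagonal. Choose the sequence so that $\dim Z$ is maximal. Adding a factor on the left then does not change $Z$, so $Z$ is stable under $\Gamma$ acting on the second factor.

The generic fiber of the second projection is thus a $\Gamma$-stable subvariety of $X_L$, and so it is defined over $L^\Gamma=K$. This means that $Z=Z_0\times X$, and $Z_0=X$ because $Z$ contains the diagonal. Hence for general $x\in X$ the rational map
$$
\phi_x\colon\mathbb A^n\dashrightarrow X,\qquad t\mapsto\phi(t)x,
$$
is dominant. Its partial derivatives at $t$ are, up to sign, the values at $\phi(t)x$ of $\tilde\Gamma$-conjugates of the $\delta_i$. By generic smoothness, there are such conjugates $\eta_1,\dots,\eta_d\in K\LL$ that span the tangent space at a general point. Choose $N$ with $(\ad\eta_i)^N=0$ on $K\LL$ for all $i$.

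\vskip1mm
\noindent {\it Finite dimension.} We claim that $\dim_KK\LL\leq dN^d$. If not, take a finite-dimensional subspace $W$ of larger dimension. Take a point $x$ at which the $\eta_i$ and the elements of $W$ are regular, and at which the $\eta_i$ form a basis of the tangent space. There is a nonzero $\eta\in W$ such that
$$
(\ad\eta_1)^{j_1}\cdots(\ad\eta_d)^{j_d}\,\eta
$$
vanishes at $x$ whenever all $j_i<N$, and hence for all $j_1,\dots,j_d\geq0$. Let $r$ be the order of vanishing of $\eta$ at $x$. For $j_1+\dots+j_d=r$, these values are the $r$-th partial derivatives of the leading term of $\eta$ in the basis $\eta_i(x)$. They cannot all vanish, which proves the claim.

\vskip1mm
\noindent {\it Boundedness.} The image of $\tilde\Gamma$ in $GL(K\LL)$ is generated by the connected algebraic groups $\exp(K\ad\delta)$, so it is a product of finitely many of them. It therefore suffices to show that the kernel is bounded. An element $z$ of the kernel commutes with all $\phi(t)$. So for general $x$, its graph is the closure of the image of $(\phi_x,\phi_{z(x)})\colon\mathbb A^n\dashrightarrow X\times X$. This map is given by polynomials whose degrees are bounded independently of $x$ and $z$. Hence the graph of $z$ has bounded degree.

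Thus $\tilde\Gamma$ is bounded. By Theorem \ref{T-Weil}, it is an algebraic group $H$ acting on a model of $X$. It is generated by copies of $\G_a$, so it is connected and linear. Every finite-index subgroup of $\Gamma$ meets each of these copies in a dense subgroup, so it is dense in $H$. Finally, $H$ has a dense orbit by Rosenlicht's theorem, since $L^H=K$.
\end{proof}

\section{Proofs of Theorems \ref{T-main} and \ref{T-fg}}\label{S-6}

We first treat Chevalley groups over rings, where the hypothesis of Proposition \ref{P-criterion} follows from the Steinberg relations. We then turn to $G(k)^+$, where opposite roots require a separate argument.

\vskip2mm

\noindent {\it Proof of Theorem \ref{T-main}{\rm(ii)} and Theorem \ref{T-fg}.} Let $e_\alpha(r)$ and $h_\alpha(c)$ be the usual elements of $E(\Phi,R)$. For each prime $p$ invertible in $R$, we have $h_\alpha(p)e_\alpha(r)h_\alpha(p)^{-1}=e_\alpha(r)^{p^2}$. By Theorem \ref{T-key}, some power $\rho(e_\alpha(r))^n$ is unipotent. Put
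$$
\xi_\alpha(r)=\tfrac1n\log\rho(e_\alpha(r))^n,\qquad u_\alpha(r)=\exp\xi_\alpha(r),\qquad s_\alpha(r)=\rho(e_\alpha(r))\,u_\alpha(r)^{-1}.
$$
These do not depend on $n$, and $s_\alpha(r)$ has finite order. If $R$ is a $\Q$-algebra, then $s_\alpha(r)=1$ by Corollary \ref{C-unip}.

Fix a system of positive roots and a finite subset of $R$ containing 1. Let $R_j$ be the additive group generated by the products of $j$ elements of this subset. Then $\prod_{\alpha>0}e_\alpha(R_{\mathrm{ht}\,\alpha})$ is a nilpotent group. Its image under $\rho$ is a finite product of bounded cyclic groups, and so it is bounded. The closure of this image is nilpotent, and is finite modulo the normal subgroup generated by its copies of $\G_a$. So the closure is the direct product of a unipotent group and a finite group.

Any two non-opposite roots are positive for some ordering. It follows that the $u_\alpha(r)$ and the $s_\alpha(r)$ separately satisfy the Steinberg relations, and that $s_\alpha(r)$ commutes with $u_\beta(r')$ for $\beta\neq-\alpha$. In the commutator relation for $u_\alpha(ir)$ and $u_\beta(jr')$, where $i,j\in\Z$, take logarithms and compare the coefficients of $ij$. This gives
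\begin{equation}\label{E-St}
[\xi_\alpha(r),\xi_\beta(r')]=N_{\alpha\beta}\,\xi_{\alpha+\beta}(rr')\qquad(\beta\neq-\alpha).
\end{equation}
Here $N_{\alpha\beta}$ is a nonzero integer if $\alpha+\beta\in\Phi$, and the right side is zero otherwise.

Let $\LL_\alpha$ be the $\Q$-span of $\xi_\alpha(R)$, and let $\LL_0=\sum_\alpha[\LL_\alpha,\LL_{-\alpha}]$. By \eqref{E-St} and the Jacobi identity, $[\LL_\alpha,\LL_{-\alpha}]$ normalizes $\LL_\beta$ for $\beta\neq\pm\alpha$. Since the rank is at least 2, we can write $\alpha=\beta+\gamma$ with roots $\beta,\gamma\neq\pm\alpha$, and then $\LL_{\pm\alpha}=[\LL_{\pm\beta},\LL_{\pm\gamma}]$. So $\LL_0$ normalizes every $\LL_\beta$. Thus $\LL=\LL_0+\sum_\alpha\LL_\alpha$ is a Lie algebra, and $(\ad\xi_\alpha(r))^4=0$ on it because root strings have at most four members. Proposition \ref{P-criterion} therefore applies to the group $\Gamma_u$ generated by the $u_\alpha(r)$. This proves Theorem \ref{T-main}(ii).

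Now let $R$ be as in Theorem \ref{T-fg}. The equality $\LL_{-\alpha}=[\LL_{-\beta},\LL_{-\gamma}]$ shows that $s_\alpha(r)$ also commutes with $u_{-\alpha}(r')$. So on the Steinberg group $\mathrm{St}(\Phi,R)$, the map $\rho$ is the product of two homomorphisms $s$ and $u$ with commuting images. It suffices to show that $s$ has finite image, for then $\rho(\ker s)$ has finite index in $\Gamma_u$.

The group $E(\Phi,R)$ is finitely generated. So its image, and with it all the $s_\alpha(r)$, is defined over a finitely generated field. Over such a field, the finite subgroups of $\Bir(X)$ have bounded order, by the theorem of Prokhorov and Shramov \cite[Theorem 1.4]{PS} combined with \cite{Bi}. Hence the torsion abelian groups $s_\alpha(R)$ are finite. Since $(\Phi,R)$ is a nice pair, the commutator relations show in the usual way that $I=\{r\mid s_\alpha(r)=1\}$ is an ideal independent of $\alpha$. So $s$ factors through the Steinberg group of the finite ring $R/I$, which is finite (see \cite[\S4]{IR}). \hfill$\Box$

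\vskip3mm

We now consider $\Gamma=G(k)^+$ and a homomorphism $\rho\colon\Gamma\to\Bir(X)$. Let $\g$ be the Lie algebra of $G$, let $S$ be a maximal $k$-split torus, and let $\g_\alpha$ be the relative root spaces. The group $\Gamma$ is generated by the sets $\exp\g_\alpha$.

By the Jacobson--Morozov theorem, each nilpotent $x\in\g$ comes from a homomorphism $SL_2\to G$, and this homomorphism maps $SL_2(k)$ into $\Gamma$. So $\rho(\exp x)$ is unipotent by Corollary \ref{C-unip}, and we can define
$$
\xi(x)=\log\rho(\exp x)\in\Der_K(L).
$$
The map $\xi$ is $\Gamma$-equivariant.

Let $\n$ be the Lie algebra of a unipotent $k$-subgroup of $G$. It is the directed union of its finite-dimensional $\Q$-subalgebras $\n_1$. Each group $\exp\n_1$ is a finite product of groups $\exp(\Q x)$, so its image under $\rho$ is bounded and has unipotent closure. By the Malcev correspondence, $\xi|_\n$ is a homomorphism of Lie algebras over $\Q$.

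Each nonzero $y\in\g_{-\alpha}$ belongs to an $\mathfrak{sl}_2$-triple $(e(y),h_\alpha,y)$ with $e(y)\in\g_\alpha$. The corresponding cocharacter centralizes $S$, so it takes values in $S$. We have $\alpha(h_\alpha)=2$, and $h_\alpha$ is orthogonal to $\ker\alpha\subset\mathrm{Lie}\,S$ for the Killing form. So $h_\alpha$ and the cocharacter $\alpha^\vee$ do not depend on $y$, and $\alpha^\vee(k^\times)\subset\Gamma$. The representation theory of $\mathfrak{sl}_2$ shows that $\ad y$ is injective on $\g_\alpha$, so that $e(y)$ is unique, and that $\g_{2\alpha}=[\g_\alpha,\g_\alpha]$. By symmetry, every nonzero element of $\g_\alpha$ has the form $e(y)$.

\begin{lemma}\label{L-opposite}
For any relative roots $\alpha,\beta$ and any $x\in\g_\alpha$, $y\in\g_\beta$, some power of $\ad\xi(x)$ kills $\xi(y)$.
\end{lemma}

\begin{proof}
Unless $\beta$ is a negative multiple of $\alpha$, both $x$ and $y$ lie in the Lie algebra of a unipotent subgroup, and the claim is clear. Changing notation, we may thus assume that $\alpha/2$ is not a root, that $x\in\n=\g_\alpha+\g_{2\alpha}$, and that $y\in\g_{-\alpha}+\g_{-2\alpha}$.

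For all sufficiently large finite-dimensional $\Q$-subalgebras $\n_1\subset\n$, the sets $\xi(\n_1)$ have the same $L$-span, and hence the same common kernel. Lemma \ref{L-ring} then attaches the same ring $A$ to the closures of all the groups $\rho(\exp\n_1)$. This ring has no $\xi(\n)$-stable ideals other than $0$ and $A$. It is stable under $\rho(\exp\n)$ and $\rho(\alpha^\vee(k^\times))$, and $\xi(x)$ is locally nilpotent on it.

It suffices to prove that $\xi(y)A\subset A$ for all $y\in\g_{-\alpha}$. Indeed, the same then holds for $y\in\g_{-2\alpha}$. For $f\in A$ and large $n$, every term of
$$
\bigl((\ad\xi(x))^n\xi(y)\bigr)f=\sum_j(-1)^j\binom nj\,\xi(x)^{n-j}\,\xi(y)\,\xi(x)^jf
$$
then vanishes, and we apply this to finitely many $f$ that generate $L$.

Say that a derivation $\eta$ has a {\it pole} at a height one prime $\p$ of $A$ if $\eta A_\p\not\subset A_\p$. As $A$ is a localization of a smooth finitely generated $K$-algebra, $\eta$ has finitely many poles, and it preserves $A$ if it has none. Fix $\p$, and let $\mathfrak r$ be the $\Q$-subspace of those $y\in\g_{-\alpha}$ for which $\xi(y)$ has no pole at $\p$. We assume that $\mathfrak r\neq\g_{-\alpha}$ and derive a contradiction.

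\vskip1mm
(a) {\it If $y\notin\mathfrak r$, then $\xi(e(y))\p\subset\p$.} The copy of $SL_2(\Q)$ attached to $y$ has bounded image, since it is a finite product of unipotent one-parameter subgroups. The Lie algebra of the closure of this image is finite-dimensional and contains $\xi(y)$. The poles of its elements form a finite set that contains $\p$. This set is permuted by the divisible group $\{\exp(t\xi(e(y)))\mid t\in\Q\}$, which must therefore fix $\p$. Taking the coefficient of $t$ gives (a).

\vskip1mm
(b) {\it $\mathfrak r$ is a $k$-subspace.} It is enough to show that for $y\notin\mathfrak r$, the $\Q$-subspace $J=\{b\in k\mid by\in\mathfrak r\}$ is zero. Let $c\in k^\times$ act on $A$ by $\rho(\alpha^\vee(c^{-1}))$, so that it takes $\xi(y)$ to $\xi(c^2y)$. Let $C\subset k^\times$ be the stabilizer of $\p$. If $c^2\notin J$, then $c^{-1}\cdot\p$ is a pole of $\xi(y)$. Hence the set $\Omega=\{c\mid c^2\notin J\}$ lies in finitely many cosets of $C$.

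Let $z\in k^\times$. Modulo $J$, both $(1+t/z)^2$ and $(z+t)^2$ are polynomial functions of $t\in\Q$, and they are nonzero because $1\notin J$. So for suitable $t$, both $1+t/z$ and $z+t$ lie in $\Omega$, and $z$ is their ratio. Thus $C$ has finite index $n$ in $k^\times$. The space $J$ is stable under multiplication by the squares of elements of $C$, and hence by all $2n$-th powers. These span $k$ over $\Q$. So $J$ is a proper ideal of $k$, and $J=0$.

\vskip1mm
Let $\mathfrak q$ be the $\Q$-span of the $e(y)$ with $y\notin\mathfrak r$. Since $e(cy)=c^{-1}e(y)$, it is a $k$-subspace by (b). For $y\neq0$, the condition $e(y)\in\mathfrak q$ says that $\dim([\mathfrak q,y]+kh_\alpha)\leq\dim\mathfrak q$, which is Zariski-closed in $y$. It holds outside the proper subspace $\mathfrak r$, so it holds for all $y\neq0$. Hence $\mathfrak q=\g_\alpha$. By (a), $\p$ is stable under $\xi(\g_\alpha)$, and so under $\xi(\n)$. This is the required contradiction.
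\end{proof}

\noindent {\it Proof of Theorem \ref{T-main}{\rm(i)}.} Let $\LL$ be the Lie algebra over $\Q$ generated by the spaces $\xi(\g_\alpha)$. By Lemma \ref{L-opposite}, $\ad\xi(x)$ is locally nilpotent on $\LL$ for every $x\in\g_\alpha$. By \eqref{E-Ad}, $\rho(\exp x)$ acts on $\LL$ as $\exp(\ad\xi(x))$. We must show that $\ad\xi(x)$ is nilpotent.

Choose a system of positive roots, and let $U$ and $U^-$ be the unipotent radicals of the corresponding opposite minimal parabolic subgroups. Put $\lambda=\sum_{\alpha>0}\alpha^\vee$, so that $\langle\alpha,\lambda\rangle>0$ for $\alpha>0$. The element $\lambda(2)\in\Gamma$ acts on $\xi(\g_\alpha)$ by the scalar $2^{\langle\alpha,\lambda\rangle}$. Its eigenspaces therefore define a grading $\LL=\bigoplus_{j\in\Z}\LL_j$. Let $c=\max_\alpha\langle\alpha,\lambda\rangle$.

Every nilpotent $x\in\g$ lies in the Lie algebra of the unipotent radical of a minimal parabolic $k$-subgroup. By the Bruhat decomposition, $x=\Ad(v)x'$, where $v\in U(k)$ and $x'$ lies in the sum of the root spaces for some positive system. Then $\xi(x')\in\bigoplus_{j\geq-c}\LL_j$, and $v$ preserves this subspace, so $\xi(x)$ lies in it too. The same argument with $U^-$ shows that $\xi(x)\in\bigoplus_{j\leq c}\LL_j$.

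The $\Q$-span of all the $\xi(x)$ is $\Gamma$-stable. So it is stable under brackets with the generators of $\LL$, and hence equals $\LL$. Thus $\LL_j=0$ for $|j|>c$, and $(\ad\xi(x))^{2c+1}=0$ on $\LL$ for all $x\in\g_\alpha$. Proposition \ref{P-criterion} completes the proof. \hfill$\Box$

\section{Examples and applications}\label{S-7}

We begin with groups over number fields.

\vskip2mm

\noindent {\it Proof of Corollary \ref{C-number}.} Put $\Gamma=G(k)=\mathcal G(\Q)$. We use two known facts. First, $\Gamma=G(k)^+$ (see \cite{Gi}), so $\Gamma$ has no proper subgroups of finite index. Second, every linear representation of $\Gamma$ in characteristic 0 is the restriction of a rational representation of $\mathcal G$. This follows from the first fact and \cite[Chapter VIII, Theorem B]{Mar}.

By Theorem \ref{T-main}, $\Gamma$ therefore acts on $\bar L$ through a regular action of $\mathcal G_{\bar F}$ on $Y$. So for $f\in L$, the map $\gamma\mapsto\rho(\gamma)f$ is given by a rational function on $\mathcal G$ with coefficients in $\bar L$. Its values on the Zariski-dense set $\Gamma$ lie in $L$, so it is defined over $L$. Applying this to generators of $L$, we obtain a rational map $\mathcal G_K\times X\dashrightarrow X$ that specializes to $\rho(\gamma)^{-1}$ for all $\gamma$ in a nonempty Zariski-open subset $\Omega\subset\Gamma$. Thus $\rho(\Omega)$ is bounded. As $\Gamma=\Omega\Omega^{-1}$, the group $\rho(\Gamma)$ is bounded. Its closure is generated by copies of $\G_a$, so it is linear, and the second fact extends $\rho$ to $\mathcal G_K$.

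Suppose now that $X$ is affine and that $\Gamma$ acts by automorphisms. For $f\in K[X]$, consider the functions $\rho(\gamma)f$ on a smooth projective completion of a resolution of $X$. Their polar divisors have bounded degree and are supported on the boundary. So these functions span a finite-dimensional space, on which the action of $\Gamma$ extends to $\mathcal G_K$. By density, these extensions are compatible with one another and with multiplication. \hfill$\Box$

\vskip2mm

Next, we combine our results with the linear rigidity theorems of Rapinchuk.

\begin{thm}\label{T-standard}
Let $(\Phi,R)$ be a nice pair with $\Phi$ of rank $\geq2$, where $R$ is one of the following:

\noindent {\rm (a)} a field of characteristic 0;

\noindent {\rm (b)} the coordinate ring of a smooth irreducible affine curve over a number field;

\noindent {\rm (c)} $\mathcal O[t]$, where $\mathcal O$ is a ring of $S$-integers in a number field in which at least $\dim X$ prime numbers are invertible.

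\noindent Let $E(\Phi,R)$ act birationally on $X$. Then there is a finite-index subgroup $\Gamma'$ with the following property, where $F=L^{\Gamma'}$. There exist a finite-dimensional commutative $\bar F$-algebra $B$, a ring homomorphism $R\to B$, and a regular action of the algebraic group $G_\Phi(B)$ on a model of $L\otimes_F\bar F$, such that $\Gamma'$ acts through the induced map $E(\Phi,R)\to G_\Phi(B)$. In cases {\rm(a)} and {\rm(b)}, $\Gamma'=E(\Phi,R)$.
\end{thm}

\begin{proof}
Theorems \ref{T-main} and \ref{T-fg} give a homomorphism $\sigma$ from a finite-index subgroup to $H(\bar F)\subset GL_n(\bar F)$. Induce it to a representation of $E(\Phi,R)$. For the three types of rings, \cite[Main Theorem]{IR}, \cite[Theorem 1.5]{IR2} and \cite[Corollary 1.3]{IR2} respectively state that this representation agrees, on a finite-index subgroup, with the pullback of a rational representation of $G_\Phi(B)$ along a ring homomorphism $R\to B$ with Zariski-dense image. Finite-index subgroups have dense image in the connected group $G_\Phi(B)$. So $G_\Phi(B)$ preserves the subrepresentation $\sigma$ and acts on it through $H$. In cases (a) and (b), $E(\Phi,R)$ is generated by divisible groups and has no proper subgroups of finite index.
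\end{proof}

For example, if $\partial$ is a nonzero derivation of $K$, then $r\mapsto r+\partial(r)\varepsilon$ maps $K$ to the dual numbers $K[\varepsilon]$. It gives an action of $SL_n(K)$ on the tangent bundle of $\mathbb P^{n-1}$, so algebras $B$ with nilpotent elements do occur.

Finally, our results show that unipotence is a purely group-theoretic property. Over uncountable fields, Regeta, Urech, and van Santen \cite{RUS} proved that the abstract group $\Bir(X)$ determines whether $X$ is ruled. Part (b) below holds over every algebraically closed field of characteristic 0 and involves only one countable subgroup.

\begin{cor}\label{C-char}
{\rm (a)} An element $g\in\Bir(X)$ is unipotent if and only if it is the image of $1\in\Q$ under a homomorphism $\Q\rtimes\Q^\times\to\Bir(X)$. Hence for any irreducible variety $X'$ over an algebraically closed field of characteristic 0, every abstract homomorphism $\Bir(X')\to\Bir(X)$ takes unipotent elements to unipotent elements.

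\noindent {\rm (b)} The variety $X$ is ruled if and only if $\Bir(X)$ contains a subgroup isomorphic to $PSL_2(\Q)$.
\end{cor}

\begin{proof}
Let $g\neq1$ be unipotent, with logarithm $\delta$ and field of invariants $F$. Choose $f\in L$ with $\delta f\neq0$ and $\delta^2f=0$, and put $x=f/\delta f$. Then $L=F(x)$ and $gx=x+1$. So $X$ is ruled, and $g$ is the standard unipotent element of a subgroup $PGL_2(\Q)\subset\Bir(X)$. Conversely, Corollary \ref{C-unip} shows that the unipotent elements of $\Q\rtimes\Q^\times$ and of $SL_2(\Q)$ have unipotent images in $\Bir(X)$. As $PSL_2(\Q)$ acts faithfully on every ruled variety, both assertions follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFKKZ} I.~Arzhantsev, H.~Flenner, S.~Kaliman, F.~Kutzschebauch, M.~Zaidenberg, {\it Flexible varieties and automorphism groups}, Duke Math. J. {\bf 162} (2013).

\bibitem{BMS} H.~Bass, J.~Milnor, J.-P.~Serre, {\it Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES {\bf 33} (1967).

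\bibitem{Bi} C.~Birkar, {\it Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. {\bf 193} (2021).

\bibitem{BD} J.~Blanc, J.~D\'eserti, {\it Degree growth of birational maps of the plane}, Ann. Sc. Norm. Super. Pisa {\bf 14} (2015).

\bibitem{Bo} J.~Bochi, {\it Inequalities for numerical invariants of sets of matrices}, Linear Algebra Appl. {\bf 368} (2003).

\bibitem{BT} A.~Borel, J.~Tits, {\it Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. {\bf 97} (1973).

\bibitem{Ca1} S.~Cantat, {\it Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. {\bf 174} (2011).

\bibitem{Ca2} S.~Cantat, {\it Morphisms between Cremona groups, and characterization of rational varieties}, Compos. Math. {\bf 150} (2014).

\bibitem{CC} S.~Cantat, Y.~de Cornulier, {\it Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. {\bf 6} (2019).

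\bibitem{CX} S.~Cantat, J.~Xie, {\it Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. {\bf 220} (2018).

\bibitem{CZ} S.~Cantat, A.~Zeghib, {\it Holomorphic actions, Kummer examples, and Zimmer program}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45} (2012).

\bibitem{Da} N.-B.~Dang, {\it Degrees of iterates of rational maps on normal projective varieties}, Proc. London Math. Soc. {\bf 121} (2020).

\bibitem{De} J.~D\'eserti, {\it Groupe de Cremona et dynamique complexe: une approche de la conjecture de Zimmer}, Int. Math. Res. Not. (2006).

\bibitem{DS} T.-C.~Dinh, N.~Sibony, {\it Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. {\bf 123} (2004).

\bibitem{Gi} P.~Gille, {\it Le probl\`eme de Kneser--Tits}, S\'eminaire Bourbaki, Exp. 983, Ast\'erisque {\bf 326} (2009).

\bibitem{GC} S.~Gonen Cohen, {\it Discontinuous actions of rational special linear groups on manifolds}, arXiv:2610.15653.

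\bibitem{KZ} H.~Kraft, M.~Zaidenberg, {\it Algebraically generated groups and their Lie algebras}, J. London Math. Soc. {\bf 109} (2024).

\bibitem{La} R.~Lazarsfeld, {\it Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{LU} A.~Lonjou, C.~Urech, {\it Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. {\bf 170} (2021).

\bibitem{Mar} G.~A.~Margulis, {\it Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{PS} Yu.~Prokhorov, C.~Shramov, {\it Jordan property for groups of birational selfmaps}, Compos. Math. {\bf 150} (2014).

\bibitem{IR} I.~A.~Rapinchuk, {\it On linear representations of Chevalley groups over commutative rings}, Proc. London Math. Soc. {\bf 102} (2011); arXiv:1005.0422.

\bibitem{IR2} I.~A.~Rapinchuk, {\it On abstract homomorphisms of Chevalley groups over the coordinate rings of affine curves}, arXiv preprint, May 2016.

\bibitem{RUS} A.~Regeta, C.~Urech, I.~van Santen, {\it Group theoretical characterizations of rationality}, arXiv preprint, 2024.

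\bibitem{Ur} C.~Urech, {\it Remarks on the degree growth of birational transformations}, Math. Res. Lett. {\bf 25} (2018).

\bibitem{We} A.~Weil, {\it On algebraic groups of transformations}, Amer. J. Math. {\bf 77} (1955).

\bibitem{Xi} J.~Xie, {\it Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

\end{thebibliography}

\end{document}
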